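\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\IZ}{\mathbb Z}
\newcommand{\IR}{\mathbb R}
\newcommand{\Rect}{\mathcal R}
\newcommand{\Exc}{\mathcal E}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\title{Number variance of almost every rectangular box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count integer points in dilates of a diagonal ellipsoid, or equivalently eigenvalues of a rectangular box, in any dimension $d\geq 2$. Outside a set of shapes of Hausdorff dimension less than $d$, we prove Berry's formula for the number variance, uniformly from arbitrarily short windows up to the saturation scale. For the same shapes the pair correlation is Poissonian, and the lattice point remainder has a limiting distribution and an asymptotic mean square. The last statement sharpens an almost everywhere bound of Jarn\'ik to an asymptotic formula.
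\end{abstract}
\maketitle

\section{Introduction}

Fix $d\geq 2$. To $\alpha\in(0,\infty)^d$ we attach a diagonal form, its determinant and its dual norm:
$$Q(n)=\sum_{i=1}^d\alpha_in_i^2,\qquad D=\alpha_1\cdots\alpha_d,\qquad \|k\|^2=\sum_{i=1}^d \frac{k_i^2}{\alpha_i}.$$
Let $N(x)$ be the number of $n\in\IZ^d$ with $Q(n)\leq x$, let $V(x)$ be the volume of $\{Q\leq x\}$, and put $P=N-V$. All three functions vanish for $x<0$. We write $\Delta_hP(x)=P(x)-P(x-h)$. The values of $Q$ at vectors with positive integer coordinates are the Dirichlet eigenvalues $\lambda_1\leq\lambda_2\leq\cdots$ of the box with sides $\pi/\sqrt{\alpha_i}$.

Jarn\'ik \cite{Jar} showed that for almost every $\alpha$,
\begin{equation}\label{eq:jarnik}
X^{\frac{d+1}{2}}\ll\int_0^XP(x)^2\,dx\ll X^{\frac{d+1}{2}}(\log X)^{O_d(1)}.
\end{equation}
Some forms have to be excluded, since for rational forms in four or more variables the integral has order $X^{d-1}$. This leaves the true order in \eqref{eq:jarnik} undetermined. A finer problem is to evaluate the \emph{number variance}
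\begin{equation}\label{eq:variance}
\frac1X\int_0^X(\Delta_hP(x))^2\,dx.
\end{equation}
Berry and Tabor \cite{BT} conjectured that a typical box has Poisson statistics when $h$ is comparable to the mean spacing $X^{1-d/2}$. Berry \cite{Ber} predicted a formula for \eqref{eq:variance} at the longer scales as well: it should grow linearly in $h$ until $h$ reaches $\sqrt X$, and then saturate.

In the plane, limit laws for $P$ go back to Heath-Brown \cite{HB} and Bleher \cite{Ble}, and the variance in narrow elliptic strips was studied by Bleher and Lebowitz \cite{BL}. Bleher and Bourgain \cite{BB} obtained a limit law for shifted balls in higher dimensions. In the space of \emph{all} positive forms, Kelmer \cite{Kel} bounded the mean square almost everywhere up to a factor $X^\epsilon$, and Sarnak \cite{Sar} and VanderKam \cite{Van} proved almost everywhere results on correlations. Diagonal forms are a null set in that space, so these theorems say nothing about boxes. For boxes, Poisson pair correlation is known under Diophantine conditions in dimension two by Eskin, Margulis and Mozes \cite{EMM} and in dimension three by Kim, Marklof and Welsh \cite{KMW}. Bourgain \cite{Bou2} has quantitative results for certain generic diagonal forms. Here we treat boxes in every dimension, and all of these scales at once.

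Our statements involve the following data.

\begin{defin}
For $k\in\IZ^d$ let $m(k)=2^{\#\{i\,:\,k_i\neq0\}}$. For $u,v>0$ put
$$B(u)=\frac{2}{\pi^2D}\sum_{k\neq0}\frac{m(k)\sin^2(\pi u\|k\|/2)}{\|k\|^{d+1}},\qquad C=\frac{1}{2\pi^2D}\sum_{k\neq 0}\frac{m(k)}{\|k\|^{d+1}},$$
$$\Phi(v)=\frac{1}{Dv^{d/2}}\sum_{k\neq0}m(k)e^{-2\pi\|k\|^2/v}.$$
For $\re s>0$ put
$$E(s)=\sum_{n\in\IZ^d}e^{-\pi sQ(n)}-D^{-1/2}s^{-d/2}.$$
\end{defin}

As a function of $t$, $|E(\sigma+it)|^2$ is the spectral form factor at energy about $1/\sigma$. Our first result says that its mean is given by Berry's diagonal approximation for all times, with a power saving.

\begin{thm}\label{thm:form}
There is a set $\Exc_d\subset(0,\infty)^d$ of Hausdorff dimension at most $d-\frac{1}{50(d+1)}$ with the following property. If $\alpha\notin\Exc_d$ and $0<\eta<\frac1{200}$, then for all $0<\sigma\leq\sigma_0(\alpha)$ and all $T>0$,
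$$\sigma^{d/2}\int_0^T|E(\sigma+it)|^2\,dt=\int_0^T\Phi(t^2/\sigma)\,dt+O_{\alpha,\eta}(\sigma^\eta T).$$
\end{thm}

From this we deduce the main theorem.

\begin{thm}\label{thm:main}
Let $d\geq2$. For all $\alpha$ outside a set of Hausdorff dimension at most $d-\frac{1}{50(d+1)}$, and in particular for almost every $\alpha$, the following hold.
\begin{enumerate}
\item[(a)] For every fixed $A>0$, uniformly in $0<h\leq A\sqrt X$, as $X\to\infty$,
$$\int_0^X(\Delta_hP(x))^2\,dx\sim\int_0^Xx^{\frac{d-1}{2}}B(h/\sqrt x)\,dx.$$
If $h=o(\sqrt X)$, both sides are asymptotic to $2^dhV(X)$.
\item[(b)] We have $\int_0^XP(x)^2\,dx\sim\frac{2C}{d+1}X^{\frac{d+1}{2}}$.
\item[(c)] The function $R^{-\frac{d-1}{2}}P(R^2)$, $R\geq 1$, is almost periodic in the Besicovitch $B^2$ sense. It has a limiting distribution with mean $0$ and variance $C$.
\item[(d)] The rescaled eigenvalues $\xi_j=2^{-d}V(\lambda_j)$ have Poisson pair correlation: for every $L>0$,
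$$\lim_{Y\to\infty}\frac1Y\#\{(i,j):i\neq j,\ \xi_i\leq Y,\ |\xi_i-\xi_j|\leq L\}=2L.$$
\end{enumerate}
\end{thm}

The factor $2^d$ in (a) is the multiplicity caused by sign changes. For $d=2,3$ the theorem overlaps with the work cited above. We know of no earlier proof of any of the four statements for almost every box when $d\geq4$. Our results concern second order statistics: we do not prove the Berry--Tabor conjecture for the gap distribution, nor the conjectured pointwise bound for $P$.

Like Jarn\'ik, we begin by expressing the second moment as an integral of a product of theta functions; see also Marklof \cite{Mar} for the use of theta sums in pair correlation. We then integrate along rays through the origin instead of vertical lines. On a ray, the coefficient $\alpha_i$ acts by multiplicative translation and the theta transformation is a reflection. The off-diagonal part of each factor thus becomes a convolution operator, whose norm we bound by van der Corput's method. Mellin analysis in the coefficients of a diagonal form was used for related problems by Bourgain \cite{Bou1} and by Blomer, Bourgain, Radziwi\l\l\ and Rudnick \cite{BBRR}. We remove the off-diagonal parts one factor at a time, pass to individual forms by a covering argument, and finish with a Tauberian theorem.

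\section{The second moment as a theta integral}\label{sec:theta}

Throughout, $s=\sigma+it$ with $\sigma>0$. Let $\theta(z)=\sum_{n\in\IZ}e^{-\pi n^2z}$, so that $\theta(1/z)=\sqrt z\,\theta(z)$. Then
$$\Theta(s):=\prod_{i=1}^d\theta(\alpha_is)=\sum_{k\in\IZ^d}E_k(s),\qquad E_k(s)=D^{-1/2}s^{-d/2}e^{-\pi\|k\|^2/s},$$
and $E=\Theta-E_0$. For a real function $f$ of polynomial growth on $(0,\infty)$, write $\mathcal Lf(s)=\int_0^\infty f(x)e^{-\pi sx}\,dx$. Plancherel's theorem gives
\begin{equation}\label{eq:planch}
\int_0^\infty f(x)^2e^{-2\pi\sigma x}\,dx=\int_0^\infty|\mathcal Lf(\sigma+it)|^2\,dt.
\end{equation}
Since $\mathcal LP(s)=E(s)/(\pi s)$, the variances we want are weighted integrals of $|E|^2$.

The interaction of one fixed term $E_l$ with the others can be bounded for every form.

\begin{lemma}\label{lem:cross}
Fix $\alpha$ and $l\in\IZ^d$. For $0<\sigma\leq1$ and $T>0$,
$$\sum_{k\neq0,\ \|k\|\neq\|l\|}\left|\int_0^TE_k(s)\overline{E_l(s)}\,dt\right|\ll_{\alpha,l}\sigma^{\frac{1-d}{2}}T.$$
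\end{lemma}
\begin{proof}
For $0\leq t\leq2\sigma$ we have $\re(1/s)\geq1/(5\sigma)$, so $\sum_{k\neq0}|E_kE_l|\ll1$. Split the remaining range into dyadic intervals $[Y,Y']$ with $2\sigma\leq Y\leq Y'\leq2Y$. We have
$$E_k\overline{E_l}=D^{-1}|s|^{-d}\,e^{-\pi(\|k\|^2+\|l\|^2)\sigma/|s|^2}\,e^{\pi i(\|k\|^2-\|l\|^2)t/|s|^2}.$$
The two real factors that depend on $t$ are monotone. The derivative of $t/|s|^2$ is monotone and of size $\asymp Y^{-2}$. Also $|\|k\|^2-\|l\|^2|\gg_{\alpha,l}\|k\|$ for the $k$ in the sum. By the first derivative test, the interval contributes
$$\ll Y^{2-d}\sum_{k\neq0}\|k\|^{-1}e^{-\|k\|^2\sigma/(2Y^2)}\ll Y^{2-d}(Y^2/\sigma)^{\frac{d-1}{2}}=\sigma^{\frac{1-d}{2}}Y.$$
Now sum over $Y$.
\end{proof}

\section{Diagonal and off-diagonal pairs}\label{sec:pairs}

Put $G(z)=\sqrt{\re z}\,|\theta(z)|^2$. The theta transformation gives $G(z)=G(1/\bar z)$, and
\begin{equation}\label{eq:F}
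F(s):=D^{1/2}\sigma^{d/2}|\Theta(s)|^2=\prod_{i=1}^dG(\alpha_is).
\end{equation}
Expand $|\theta|^2$ as a sum over pairs $(n,n')$. The pairs with $n'=\pm n$ contribute $g(\re z)$ to $G(z)$, where
$$g(y)=\sqrt y\,(2\theta(2y)-1)=\sqrt2\,\theta\big(\tfrac1{2y}\big)-\sqrt y.$$
These two expressions show that, for all $y>0$,
\begin{equation}\label{eq:g}
g(y)=\sqrt2+O(\sqrt y),\qquad yg'(y)\ll\sqrt y.
\end{equation}

In this section and the next we fix a ray with direction $\omega=\delta+i\gamma$, where $0<\delta\leq\frac12$ and $\gamma=\sqrt{1-\delta^2}$. In the coordinates $a=n+n'$, $b=n-n'$, the remaining pairs contribute
\begin{equation}\label{eq:H}
H(r):=G(r\omega)-g(r\delta)=\sqrt{r\delta}\sum_{\substack{a\equiv b\ (2)\\ ab\neq0}}e^{-\pi r\delta(a^2+b^2)/2}e^{-\pi i\gamma rab}.
\end{equation}

\begin{lemma}\label{lem:L2}
Let $c,\epsilon>0$. For $U\geq c$ we have $\int_U^{2U}|H(r)|^2\,\frac{dr}{r}\ll_{c,\epsilon}\delta^{-\epsilon}$.
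\end{lemma}
\begin{proof}
We may assume $\epsilon<1$. Let $M=\delta^{-\epsilon}/(U\delta)$. Since $\sum_{a\neq0}e^{-\pi ya^2/4}\leq2y^{-1/2}$, the terms of \eqref{eq:H} with $a^2+b^2>M$ contribute
$$\ll (r\delta)^{-1/2}e^{-\pi\delta^{-\epsilon}/4}\ll1.$$
In the other terms $|ab|\leq M\ll\delta^{-2}$, so each value $j=ab$ occurs $O(\delta^{-\epsilon})$ times. Expand the square of their sum. A pair of terms with products $j,j'$ gives, for some $\lambda>0$,
$$\delta\int_U^{2U}e^{-\lambda r}e^{-\pi i\gamma(j-j')r}\,dr\ll\delta\min(U,|j-j'|^{-1}).$$
The total is $\ll\delta^{1-2\epsilon}M(U+\log(2+M))\ll\delta^{-4\epsilon}$, and $\epsilon$ is arbitrary.
\end{proof}

\section{Mellin coefficients along a ray}\label{sec:mellin}

The function $H$ need not be small in mean square. We show that its localized Mellin coefficients are all small. We use the classical estimate
\begin{equation}\label{eq:weyl}
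\sum_{a\leq Z}a^{-1/2-i\xi}\ll|\xi|^{1/6}\log|\xi|\qquad(|\xi|\geq2,\ Z\ll|\xi|).
\end{equation}
It follows by applying van der Corput's third derivative test to the dyadic blocks below $|\xi|^{2/3}$, and his second derivative test to those above \cite[Theorems 5.9 and 5.11]{Tit}. The bound persists if $a$ is restricted to even integers, and hence also if it is restricted to odd integers.

\begin{prop}\label{prop:mellin}
Let $\chi\in C_c^\infty(0,\infty)$ and $c>0$. Uniformly in $U\geq c$ and $\xi\in\IR$,
$$\int_0^\infty\chi(r/U)H(r)r^{i\xi}\,\frac{dr}{r}\ll_{\chi,c}\delta^{1/12}\log^2(1/\delta).$$
\end{prop}
\begin{proof}
Separate the terms of \eqref{eq:H} by the sign of $ab$, and substitute $u=r|ab|$ in each. The integral becomes
\begin{equation}\label{eq:Aint}
2\sqrt\delta\sum_\pm\int_0^\infty A(u)\,u^{-1/2+i\xi}e^{\pm\pi i\gamma u}\,du,
\end{equation}
where
$$A(u)=\sum_{\substack{a,b\geq1\\ a\equiv b\ (2)}}(ab)^{-1/2-i\xi}\,\chi\Big(\frac{u}{Uab}\Big)e^{-\lambda},\qquad \lambda=\frac{\pi\delta u}{2}\Big(\frac ab+\frac ba\Big)\geq\pi\delta u.$$
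Only terms with $ab\ll u$ occur; in particular $A$ is supported on $u\gg1$. The function $uA'(u)$ consists of two sums of the same shape, with $x\chi'(x)$ in place of $\chi(x)$ or with $-\lambda e^{-\lambda}$ in place of $e^{-\lambda}$.

For a power of two $Y$, put
$$A_Y=\sup_{Y\leq u\leq2Y}\big(|A(u)|+|uA'(u)|\big),\qquad I_Y=\max_\pm\sup_{Y\leq Y'\leq2Y}\left|\int_Y^{Y'}u^{-1/2+i\xi}e^{\pm\pi i\gamma u}\,du\right|.$$
Integrating by parts, we see that $[Y,2Y]$ contributes $O(\sqrt\delta A_YI_Y)$ to \eqref{eq:Aint}. Trivially,
\begin{equation}\label{eq:trivial}
A_Y\ll e^{-\delta Y}\sqrt Y\log(2+Y).
\end{equation}

Suppose first that $Y\notin[|\xi|/20,|\xi|]$. The derivative $\xi/u\pm\pi\gamma$ of the phase is monotone and at least $1$ in absolute value, so $I_Y\ll Y^{-1/2}$. By \eqref{eq:trivial}, all such $Y$ together contribute $O(\sqrt\delta\log^2(1/\delta))$.

There remain $O(1)$ values of $Y$, all comparable to $|\xi|$. For these the second derivative test gives $I_Y\ll1$. We claim that
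\begin{equation}\label{eq:AY}
A_Y\ll e^{-\delta Y}Y^{5/12}\log(2+Y).
\end{equation}
If $|\xi|<2$ this follows from \eqref{eq:trivial}. Otherwise, by symmetry, it is enough to treat the terms with $a\geq b$ (or $a>b$), for which $b\ll\sqrt Y$. Fix $b$. Since $\lambda$ increases with $a$, each of the weights above has supremum and total variation $O(e^{-\delta Y})$ as a function of $a$. By \eqref{eq:weyl} and partial summation, the sum over $a$ is
$$\ll b^{-1/2}e^{-\delta Y}Y^{1/6}\log(2+Y).$$
Summing over $b$ proves \eqref{eq:AY}. Its right side is $O(\delta^{-5/12}\log(1/\delta))$, and $\frac12-\frac5{12}=\frac1{12}$.
\end{proof}

\section{Averaging over the cone of diagonal forms}\label{sec:cone}

Fix $\Lambda\geq2$. Let $\Omega=[1/\Lambda,\Lambda]^d$, with the measure $d\mu=\prod_i d\alpha_i/\alpha_i$. Implied constants may now depend on $d$, $\Lambda$ and $\epsilon$.

\begin{prop}\label{prop:ray}
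Let $\omega=\delta+i\gamma$ be as above, let $U\geq\frac14$, and let $w$ be a measurable function on $[U,4U]$ with $|w|\leq1$. Then
$$\left\|\int_U^{4U}w(r)\Big(\prod_iG(\alpha_ir\omega)-\prod_ig(\alpha_ir\delta)\Big)\frac{dr}{r}\right\|_{L^2(\mu)}\ll\delta^{\frac1{12}-\epsilon}(1+U\delta)^{d/2}.$$
\end{prop}
\begin{proof}
The integrand telescopes to $\sum_iH(\alpha_ir)f_i(r)$, where
$$f_i(r)=w(r)\prod_{j<i}G(\alpha_jr\omega)\prod_{j>i}g(\alpha_jr\delta)$$
does not depend on $\alpha_i$. Choose $\chi$ equal to $1$ on $[1/\Lambda,4\Lambda]$. In the $i$-th term we may replace $H$ by $\chi(\cdot/U)H$. Plancherel's theorem on the multiplicative group and Proposition \ref{prop:mellin} then give
$$\int_{1/\Lambda}^\Lambda\left|\int_U^{4U}H(\alpha_ir)f_i(r)\frac{dr}{r}\right|^2\frac{d\alpha_i}{\alpha_i}\ll\delta^{\frac16-\epsilon}\int_U^{4U}|f_i(r)|^2\frac{dr}{r}.$$
For fixed $r$, the integral of $|f_i(r)|^2$ over the other coordinates factors. By Lemma \ref{lem:L2} and \eqref{eq:g}, each factor is $O(\delta^{-\epsilon}(1+U\delta))$.
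\end{proof}

We now assemble the rays into rectangles.

\begin{defin}
Let $S$ and $T$ be powers of two, with $S$ below a small absolute constant, and put $\ell=\log(1/S)$. The rectangle
$$\Rect=\{\sigma+it:\ S\leq\sigma\leq2S,\ T\leq t\leq2T\}$$
is \emph{admissible} if $T\geq\sqrt S/\ell^2$. Its \emph{aspect} is $\kappa=S/T$. For $s\in\Rect$ we put
$$K(s)=\prod_ig(\alpha_i\sigma)\quad\text{if }T\geq1,\qquad K(s)=\prod_ig\Big(\frac{\sigma}{\alpha_i|s|^2}\Big)\quad\text{if }T<1.$$
\end{defin}

On an admissible rectangle we have $\kappa\leq\sqrt S\ell^2$, so $\ell\ll\log(1/\kappa)$. In particular there are $O(j)$ admissible rectangles of aspect $2^{-j}$. By \eqref{eq:g},
\begin{equation}\label{eq:K}
|K|+S|\partial_\sigma K|+|\nabla_\alpha K|\ll\ell^{2d}.
\end{equation}

\begin{lemma}\label{lem:area}
For every measurable subset $\mathcal C$ of an admissible rectangle,
$$\left\|\iint_{\mathcal C}(F-K)\,d\sigma\,dt\right\|_{L^2(\mu)}\ll\kappa^{\frac1{12}-\epsilon}ST.$$
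\end{lemma}
\begin{proof}
Use polar coordinates $s=re^{i\phi}$, so that $d\sigma\,dt=r^2\frac{dr}{r}d\phi$. On $\Rect$ we have $T\leq r\leq4T$ and $\delta=\cos\phi\asymp\kappa$, and $\phi$ lies in an interval of length $O(\kappa)$.

If $T\geq1$, apply Proposition \ref{prop:ray} on each ray with $U=T$. If $T<1$, first use $G(\alpha_ir\omega)=G(\alpha_i^{-1}r^{-1}\omega)$. Inversion preserves $dr/r$, $\Omega$ and $\mu$, so the proposition applies with $U=1/(4T)$. In both cases the product subtracted there is $K$, and $U\delta\ll\ell^4$. Minkowski's inequality in $\phi$ gives the bound $\kappa T^2\kappa^{1/12-\epsilon}$.
\end{proof}

\section{From averages to individual forms}\label{sec:individual}

\begin{prop}\label{prop:rect}
For $\alpha\in\Omega$ outside a set of Hausdorff dimension at most $d-\frac{1}{50(d+1)}$, all but finitely many admissible rectangles $\Rect$ have the following property: for every axis-parallel rectangle $\Rect'\subset\Rect$,
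\begin{equation}\label{eq:rect}
\iint_{\Rect'}(F-K)\,d\sigma\,dt\ll\kappa^{1/50}\ell^{2d}ST.
\end{equation}
\end{prop}
\begin{proof}
Divide each side of $\Rect$ into $\lceil\kappa^{-1/50}\rceil$ equal parts, and sum over the resulting cells:
$$Z(\alpha)=\frac1{ST}\sum_{\mathcal C}\left|\iint_{\mathcal C}(F-K)\,d\sigma\,dt\right|.$$
Call $\alpha$ \emph{bad} for $\Rect$ if $Z(\alpha)>\kappa^{1/50}$. Any $\Rect'$ lies between two unions of cells whose areas differ by $O(\kappa^{1/50}ST)$. Since $F\geq0$ and $K\ll\ell^{2d}$, the bound \eqref{eq:rect} holds whenever $\alpha$ is not bad.

As $\frac1{12}-\frac2{50}>\frac1{25}$, Lemma \ref{lem:area} gives $\int Z\,d\mu\ll\kappa^{1/25}$. Hence
\begin{equation}\label{eq:markov}
\mu\{Z>\tfrac12\kappa^{1/50}\}\ll\kappa^{1/50}.
\end{equation}
Next we bound the gradient of $Z$. Put $z=\alpha_is$ if $T\geq1$ and $z=1/(\alpha_i\bar s)$ otherwise. Then $y=\re z$ satisfies $y\asymp\kappa|z|$ and $\kappa\ll y\ll\ell^4$. From $|\theta(z)|\ll1+y^{-1/2}$ and $|\theta'(z)|\ll y^{-3/2}$ we get
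$$G(\alpha_is)\ll\kappa^{-1/2},\qquad \partial_{\alpha_i}G(\alpha_is)\ll\kappa^{-3/2}.$$
Together with \eqref{eq:K}, this shows that $Z$ has Lipschitz constant $O(\kappa^{-d/2-1})$.

Partition $\Omega$ into equal cubes of side $\asymp\kappa^{d+1}$. For small $\kappa$, a cube containing a bad point lies inside the set in \eqref{eq:markov}. So the bad points are covered by $O(\kappa^{1/50-d(d+1)})$ cubes. The series
$$\sum_j j\,2^{-j(1/50-(d+1)(d-\beta))}$$
converges for $\beta>d-\frac1{50(d+1)}$. For every such $\beta$, the set of points that are bad for infinitely many rectangles therefore has $\beta$-dimensional Hausdorff measure zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:form}]
Let $\Exc_d$ be the union of these exceptional sets over $\Lambda=2,3,\dots$, and fix $\alpha\notin\Exc_d$. From now on constants may depend on $\alpha$ and $\eta$. Let $\sigma$ be small, and choose the power of two $S$ with $S\leq\sigma<2S$. Let $T_0$ be the power of two in $[\sqrt S/\ell,2\sqrt S/\ell)$.

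Consider a power of two $T\geq T_0$. The region $[S/2,4S]\times[T/2,4T]$ is a union of nine admissible rectangles, all satisfying \eqref{eq:rect}. The integral of $F$ over it is therefore $O(\ell^{2d}ST)$. Since $\Theta$ is holomorphic, $|\Theta(s)|^2+S^2|\Theta'(s)|^2$ is bounded by a constant times the mean of $|\Theta|^2$ over the disc of radius $S/2$ about $s$. By \eqref{eq:F} and \eqref{eq:K} it follows that
$$\int_T^{2T}|\partial_\sigma(F-K)(\sigma'+it)|\,dt\ll S^{-1}\ell^{2d}T\qquad(S\leq\sigma'\leq2S).$$
Let $I\subset[T,2T]$ be an interval. Apply \eqref{eq:rect} to $J\times I$, where $J\subset[S,2S]$ is an interval of length $\kappa^{1/100}S$ containing $\sigma$. Since $\kappa\leq\sqrt S\ell$, we obtain
\begin{equation}\label{eq:line}
\int_I(F-K)(\sigma+it)\,dt\ll\kappa^{1/100}\ell^{2d}T\ll\sigma^\eta T.
\end{equation}

The first formula for $g$ gives
$$\prod_ig\Big(\frac{\sigma}{\alpha_i|s|^2}\Big)=D^{1/2}\sigma^{d/2}\sum_{k\in\IZ^d}m(k)|E_k(s)|^2.$$
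This equals $K$ when $T<1$. When $T\geq1$ it equals $K+O(\sqrt\sigma)$, by \eqref{eq:g}. For $0\leq t\leq T_0$ we have $\re(1/s)\gg\ell^2$, so $\sum_{k\neq0}|E_k(s)|$ is smaller than any fixed power of $\sigma$. Summing \eqref{eq:line} over dyadic intervals, we find for every $T>0$ that
$$\sigma^{d/2}\int_0^T\Big(|\Theta|^2-\sum_{k\in\IZ^d}m(k)|E_k|^2\Big)dt\ll\sigma^\eta T.$$
Now $|\Theta|^2=|E_0|^2+2\re(E\overline{E_0})+|E|^2$, and Lemma \ref{lem:cross} with $l=0$ disposes of the middle term. Finally,
$$\sigma^{d/2}\sum_{k\neq0}m(k)|E_k|^2=\Phi(t^2/\sigma+\sigma)=\Phi(t^2/\sigma)+O(\sigma).$$
Here we used that $\Phi$ and $\Phi'$ are bounded. Near $0$ both decay faster than any power, and for $v\geq1$ we can apply \eqref{eq:g} to
$$\Phi(v)=D^{-1/2}\prod_ig\Big(\frac1{\alpha_iv}\Big)-D^{-1}v^{-d/2}.$$
This completes the proof.
\end{proof}

\section{The number variance and a Tauberian argument}\label{sec:variance}

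Fix $\alpha\notin\Exc_d$. To identify the main terms, substitute $t=\|k\|/\sqrt x$ in the $k$-th term of $\Phi$. For any bounded measurable $\psi$ this gives
\begin{equation}\label{eq:subst}
\int_0^\infty\frac{\Phi(t^2/\sigma)\psi(t)}{\sigma^{d/2}\pi^2t^2}\,dt=\frac{1}{2\pi^2D}\sum_{k\neq0}\frac{m(k)}{\|k\|^{d+1}}\int_0^\infty x^{\frac{d-1}2}\psi\Big(\frac{\|k\|}{\sqrt x}\Big)e^{-2\pi\sigma x}\,dx.
\end{equation}

\begin{prop}\label{prop:smooth}
Let $A>0$ and $0<\eta<\frac1{200}$. For small $\sigma$ and $0<h\leq A/\sqrt\sigma$,
$$\int_0^\infty\Big((\Delta_hP(x))^2-x^{\frac{d-1}{2}}B(h/\sqrt x)\Big)e^{-2\pi\sigma x}\,dx\ll_{\alpha,A,\eta}h\,\sigma^{\eta-d/2}.$$
\end{prop}
\begin{proof}
Put $W_\sigma(t)=|\int_0^he^{-\pi(\sigma+it)x}\,dx|^2$. By \eqref{eq:planch},
$$\int_0^\infty(\Delta_hP)^2e^{-2\pi\sigma x}\,dx=\int_0^\infty|E|^2W_\sigma\,dt.$$
Direct estimation and one integration by parts give
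$$W_\sigma(t)\ll\min(h,1/t)^2,\qquad W_\sigma'(t)\ll h\min(h,1/t)^2.$$
Apply Theorem \ref{thm:form} with an exponent $\eta'\in(\eta,\frac1{200})$, and let $T_1=1/(\sigma h)$. Partial integration yields
$$\int_0^{T_1}\big(\sigma^{d/2}|E|^2-\Phi(t^2/\sigma)\big)W_\sigma\,dt\ll\sigma^{\eta'}h\log(1/\sigma).$$
The theorem also gives $\sigma^{d/2}\int_0^T|E|^2\,dt\ll T$, so the range $t\geq T_1$ contributes $O(1/T_1)=O(\sigma h)$.

By Plancherel and Cauchy--Schwarz, $\int_0^\infty|W_\sigma-W_0|\,dt\ll\sigma h^2\ll h\sqrt\sigma$. Since $\Phi$ is bounded, we may replace $W_\sigma$ in the main term by $W_0(t)=4\sin^2(\pi ht/2)/(\pi t)^2$. Now use \eqref{eq:subst} with $\psi(t)=4\sin^2(\pi ht/2)$.
\end{proof}

To remove the exponential weight we use the continuity theorem for Laplace transforms \cite[Section XIII.1]{Fel}: if the transforms of positive measures $\nu_j$ on $[0,\infty)$ converge on $(0,\infty)$ to the finite transform of a measure $\nu$ without atoms, then $\nu_j[0,1]\to\nu[0,1]$.

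\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $b(u)=B(u)/u$. This is a Riemann sum of mesh $u$ for a multiple of the integrable function $\|y\|^{-d-1}\sin^2(\pi\|y\|/2)$, with weight $m(k)=2^d$ off the coordinate hyperplanes. Dominated convergence and $\int_0^\infty\rho^{-2}\sin^2(\pi\rho/2)\,d\rho=\pi^2/4$ give
$$b(0):=\lim_{u\to0}b(u)=2^{d-1}d\,V(1).$$
Thus $b$ is bounded and continuous on $[0,\infty)$. It is also positive. Indeed $B(u)=0$ would force $u\|k\|\in2\IZ$ for all $k$, whereas $\|(j,1,0,\dots)\|-\|(j,0,0,\dots)\|$ is positive and tends to zero.

It is enough to prove the asymptotic formula along sequences $X_j\to\infty$, $h_j>0$ with $h_j/\sqrt{X_j}\to u\in[0,A]$. Define
$$d\nu_j=h_j^{-1}X_j^{1-d/2}\big(\Delta_{h_j}P(X_jy)\big)^2dy,\qquad d\nu_j^*=y^{d/2-1}\,b\big(h_j/\sqrt{X_jy}\big)\,dy,$$
and $d\nu=y^{d/2-1}b(u/\sqrt y)\,dy$. The Laplace transforms of $\nu_j^*$ converge to that of $\nu$ by dominated convergence. By Proposition \ref{prop:smooth}, so do those of $\nu_j$. Hence $\nu_j[0,1]$ and $\nu_j^*[0,1]$ both tend to $\nu[0,1]>0$, which is the first assertion. When $u=0$ the limit is $2b(0)/d=2^dV(1)$, which is the second.
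\end{proof}

\section{Limit law and pair correlation}\label{sec:limit}

We enlarge $\Exc_d$ in two ways. We add the $\alpha$ for which $1/\alpha_1,\dots,1/\alpha_d$ are linearly dependent over the rationals. If $d\geq3$, we also add the $\alpha$ from which a point of $\Exc_{d-1}$ is obtained by deleting a coordinate. These sets have dimension at most $d-1$ and $d-\frac1{50d}$ respectively, so the dimension bound is unchanged. Fix $\alpha$ outside the enlarged set. Then $\|k\|=\|l\|$ if and only if $k_i=\pm l_i$ for all $i$.

\begin{proof}[Proof of Theorem \ref{thm:main}(b) and (c)]
For $k\neq0$ let
$$P_k(x)=D^{-1/2}x^{d/4}\|k\|^{-d/2}J_{d/2}(2\pi\|k\|\sqrt x).$$
Integrating the Bessel series term by term gives $\mathcal LP_k=E_k/(\pi s)$. Fix $M\geq0$. Let $P^M$ and $E^M$ be the sums of $P_k$ and $E_k$ over $0<\|k\|\leq M$. Let $\Phi_M$ and $C_M$ be defined like $\Phi$ and $C$, but with the sums restricted to $\|k\|>M$.

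By Lemma \ref{lem:cross}, the integrals of $E\overline{E^M}$ and of $|E^M|^2$ over $[0,T]$ both equal
$$\int_0^T\sum_{0<\|k\|\leq M}m(k)|E_k|^2\,dt+O_M(\sigma^{\frac{1-d}2}T).$$
Theorem \ref{thm:form} therefore gives
$$\sigma^{d/2}\int_0^T|E-E^M|^2\,dt=\int_0^T\Phi_M(t^2/\sigma)\,dt+O_M(\sigma^\eta T).$$
We insert the weight $(\pi|s|)^{-2}$. As in Section \ref{sec:individual}, the range $t\leq t_0=\sqrt\sigma/\log(1/\sigma)$ is negligible on both sides. For $t\geq t_0$ we have $|s|\sim t$, and partial integration produces an error $O_M(\sigma^\eta/t_0)=o(\sigma^{-1/2})$. By \eqref{eq:planch}, and \eqref{eq:subst} with $\psi=1$, we get
$$\int_0^\infty(P-P^M)^2e^{-2\pi\sigma x}\,dx\sim C_M\int_0^\infty x^{\frac{d-1}{2}}e^{-2\pi\sigma x}\,dx\qquad(\sigma\to0).$$
The continuity theorem now gives
\begin{equation}\label{eq:tail}
\int_0^X(P-P^M)^2\,dx\sim\frac{2C_M}{d+1}X^{\frac{d+1}{2}}.
\end{equation}
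The case $M=0$ is (b).

Let $p(R)=R^{-\frac{d-1}{2}}P(R^2)$ and
$$p_M(R)=\frac{1}{\pi\sqrt D}\sum_{0<\|k\|\leq M}\|k\|^{-\frac{d+1}{2}}\cos\Big(2\pi\|k\|R-\frac{(d+1)\pi}{4}\Big).$$
The Bessel asymptotics give $R^{-\frac{d-1}2}P^M(R^2)=p_M(R)+O_M(1/R)$. Substituting $x=R^2$ in \eqref{eq:tail} and integrating by parts, we obtain
$$\lim_{Y\to\infty}\frac1Y\int_1^Y(p-p_M)^2\,dR=C_M.$$
Since $C_M\to0$, the function $p$ is $B^2$ almost periodic. By the Kronecker--Weyl theorem, each $p_M$ has a limiting distribution, with mean $0$ and variance $C-C_M$. The last display shows that the distributions of $p$ on $[1,Y]$ are Cauchy in the quadratic Wasserstein metric as $Y\to\infty$. So they converge, and the limit has mean $0$ and variance $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(d)]
Let $N_+$ be the counting function of the $\lambda_j$, and put $\rho=2^{-d}V'$. Fix $u>0$ and $0<c_1<c_2$, and let $h=uX^{1-d/2}$ and $I=[c_1X,c_2X]$.

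On $I$ the function $\Delta_hV$ is bounded and monotone. Since $P=o(V)$, the primitive $\int_{x-h}^xP$ of $\Delta_hP$ is $o(X)$ there. Hence $\int_I\Delta_hP\,\Delta_hV=o(X)$, and (a) gives
\begin{equation}\label{eq:pairs}
4^{-d}\int_I(\Delta_hN)^2\,dx=\int_I(h\rho+h^2\rho^2)\,dx+o(X).
\end{equation}
Let $N_i$ count the points with $n_i=0$, so that $0\leq\Delta_hN-2^d\Delta_hN_+\leq\sum_i\Delta_hN_i$. If $d\geq3$, part (a) in dimension $d-1$ gives
$$\int_I(\Delta_hN_i)^2\,dx\ll hX^{\frac{d-1}{2}}+h^2X^{d-2}\ll\sqrt X.$$
If $d=2$ the same bound holds, because $\Delta_hN_i$ is bounded and its support in $I$ has measure $O(\sqrt X)$. So the left side of \eqref{eq:pairs} may be replaced by $\int_I(\Delta_hN_+)^2$.

Expand this square. The windows $[\lambda_i,\lambda_i+h)$ and $[\lambda_j,\lambda_j+h)$ overlap in length $(h-|\lambda_i-\lambda_j|)_+$. Edge effects are handled by varying $c_1$ and $c_2$ slightly. By Weyl's law, the terms $i=j$ contribute $h\int_I\rho+o(X)$. We are left with
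$$\sum_{\lambda_i\in I}\sum_{j\neq i}(h-|\lambda_i-\lambda_j|)_+=h^2\int_I\rho^2\,dx+o(X).$$
After division by $X$, the left side is a convex function of $u$ that converges pointwise to a multiple of $u^2$. Its right derivatives therefore converge as well, which means that
\begin{equation}\label{eq:count}
\#\{(i,j):i\neq j,\ \lambda_i\in I,\ |\lambda_i-\lambda_j|\leq h\}\sim2h\int_I\rho^2\,dx.
\end{equation}

Given $\epsilon>0$, take $c_1=1$ and $c_2$ close to $1$. For large $X$ and $\lambda_i\in I$, the condition $|\xi_i-\xi_j|\leq L$ lies between the two conditions $|\lambda_i-\lambda_j|\leq(1\pm\epsilon)L/\rho(X)$. By \eqref{eq:count}, the number of such pairs is $(2L+O_L(\epsilon))\int_I\rho$. Summing over intervals $I$ in geometric progression and letting $\epsilon\to0$ proves (d).
\end{proof}

\end{document}
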